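\documentclass{amsart}
\usepackage{geometry,amssymb,hyperref}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\T}{\mathbf T}
\newcommand{\bK}{\mathbf K}
\newcommand{\bF}{\mathbf F}
\newcommand{\bU}{\mathbf U}
\newcommand{\mm}{\mathbf m}
\newcommand{\nn}{\mathbf n}
\newcommand{\ww}{\mathbf w}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Her}{\mathrm{Her}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}

\newtheorem{theorem}{Theorem}[section]
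\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title[Non-vanishing for $\GL(2n)\times\GL(2)$]{On the non-vanishing of central $L$-values for $\GL(2n)\times \GL(2)$ via Hermitian Ikeda lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a positive proportion of the central values $L(1/2,\Pi\times f_K)$ are non-zero, where $f$ ranges over the newforms of fixed weight, character and prime-to-$p$ level, and $\Pi$ is a conjugate self-dual cusp form on $\GL(2n)$ over an imaginary quadratic field $K$, ordinary at a split prime $p$ and of suitably regular weight. The rank is arbitrary, and one set of newforms of positive lower density serves all such $\Pi$, with $O_\Pi(X^{1/2})$ exceptions of level at most $X$. This yields simultaneous non-vanishing, for instance for the twists of any finite number of odd symmetric powers of $\Delta$. The proof combines the $p$-adic variation of pullbacks of Hermitian Ikeda lifts with a count in completed homology.
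\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The quantitative study of non-vanishing of central $L$-values for newforms of growing level goes back to W. Duke \cite{Duk}. Soon afterwards, mollified moments led Iwaniec--Sarnak \cite{IS} and Kowalski--Michel \cite{KM} to a positive proportion of newforms $f$ with $L(1/2,f)\neq0$. Kowalski, Michel and VanderKam \cite{KMV} reached the same conclusion for $L(1/2,\Sigma\times f)$, with $\Sigma$ a fixed cusp form on $\GL(2)$.

One expects this to persist for a fixed cusp form $\Sigma$ on any $\GL(N)$, as long as the root numbers allow it. However, the conductor of $\Sigma\times f$ is roughly the $N$-th power of the size of the family, and the method of moments weakens quickly as $N$ grows. Non-vanishing twists, by holomorphic or Maass forms, were found by X. Li \cite{XLi} and Khan \cite{Kha} for $N=3$, and by Blomer--Li--Miller \cite{BLM} for $N=4$. We know of no published positive proportion theorem with $N\geq3$. For twists by characters, large ranks have been reached through congruences with non-central values, an idea due to Greenberg (see Januszewski's work \cite{Jan} and the references there).

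In this paper we obtain a positive proportion for arbitrarily large even $N$, in the family of newforms whose level grows through the powers of a prime $p$. The method is $p$-adic, so it requires the fixed form to be algebraic and ordinary at $p$. In exchange, the proportion does not depend on the fixed form or on its rank, and any finite number of forms can be treated at once.

To state the results, let $K\subset\C$ be an imaginary quadratic field of discriminant $-D$ and quadratic character $\epsilon$. Let $p\geq5$ be a prime split in $K$, and fix an isomorphism $\C\simeq\bar\Q_p$. Let $k\geq2$, put $\chi=\epsilon^k$, and let $C\in\{1,D\}$ be the conductor of $\chi$. We write $\cF(s)$ for the set of newforms of weight $k$, character $\chi$ and level dividing $Cp^s$, and $\cF=\bigcup_s\cF(s)$. One has $\#\cF(s)\asymp p^s$. The base change of $f$ to $K$ is denoted by $f_K$, and all $L$-functions have centre $1/2$.

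\begin{definition}\label{def:adm}
A unitary cuspidal automorphic representation $\Pi$ of $\GL_{2n}(\A_K)$ is {\em admissible} if $\Pi^c\simeq\Pi^\vee$ and:
\begin{itemize}
\item its parameter at infinity is $\bigoplus_{i=1}^{2n}(z/\bar z)^{w_i}$, with
\[
w_i\in \tfrac k2+\Z,\qquad w_i-w_{i+1}\geq2,\qquad w_n\geq \tfrac k2,\qquad w_{n+1}\leq-\tfrac k2;
\]
\item it is unramified above $p$, and its Satake parameters $\gamma_i$ at a prime above $p$ can be ordered so that
\begin{equation}\label{eq:ord}
u_\Pi:=p^{|w_1|+\dots+|w_{2n}|}\,\frac{\gamma_1\cdots\gamma_n}{\gamma_{n+1}\cdots\gamma_{2n}}\quad\text{is a $p$-adic unit.}
\end{equation}
\end{itemize}
\end{definition}

Condition \eqref{eq:ord} is ordinarity for the parabolic subgroup of type $(n,n)$. Our main result is the following.

\begin{theorem}\label{thm:main}
There are a subset $\cF^\circ\subset\cF$ and a constant $c>0$ with these properties.
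\begin{enumerate}
\item For all large $s$, one has $\#(\cF^\circ\cap\cF(s))\geq c\,\#\cF(s)$.
\item For every $n\geq1$ and every admissible $\Pi$ on $\GL_{2n}(\A_K)$,
\[
\#\{f\in\cF^\circ\cap\cF(s):L(1/2,\Pi\times f_K)=0\}\ll_\Pi p^{s/2}.
\]
\end{enumerate}
\end{theorem}

If $\Pi=\Sigma_K$ is a base change from $\Q$, then $L(s,\Pi\times f_K)=L(s,\Sigma\times f)L(s,\Sigma\times f\otimes\epsilon)$, and both factors are holomorphic at $1/2$. We deduce:

\begin{corollary}\label{cor:Q}
Let $\Sigma_1,\dots,\Sigma_t$ be self-dual cuspidal representations of general linear groups over $\Q$ whose base changes to $K$ are admissible. Then
\[
\liminf_{s\to\infty}\frac{\#\{f\in\cF(s):L(1/2,\Sigma_1\times f)\cdots L(1/2,\Sigma_t\times f)\neq0\}}{\#\cF(s)}\geq c.
\]
\end{corollary}

For example, take $K=\Q(\sqrt{-3})$, $p=13$ and $k=3$. The representation $\Sym^{2n-1}\Delta$ is cuspidal automorphic by \cite{NT}. It remains cuspidal over $K$, since it is unramified at $3$ and its twist by $\epsilon$ is not. Its weights are $w_i=11(2n+1-2i)/2$, and \eqref{eq:ord} holds because $a_{13}(\Delta)=-577738$ is prime to $13$.

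\begin{corollary}
There is a constant $c>0$ such that, for every $M$, the newforms $f$ of weight $3$, character $\left(\frac{-3}{\cdot}\right)$ and level of the form $3\cdot13^s$ satisfying
\[
L(1/2,\Sym^{m}\Delta\times f)\neq0\qquad\text{for all odd }m\leq M
\]
have lower density at least $c$.
\end{corollary}

The proof has three steps. First we lift $f$ to $\mathrm U(2n,2n)$, restrict the lift to $\mathrm U(n,n)\times \mathrm U(n,n)$, and pair it with forms attached to $\Pi$. Theorem \ref{thm:period} shows that this period can be non-zero only if $L(1/2,\Pi\times f_K)\neq0$. Next, the Fourier coefficients of a suitable lift are polynomials in the Hecke eigenvalues of $f$. The period therefore gives rise to an element $\cL_\Pi$ of the full $p$-adic Hecke algebra. At one Eisenstein series $E$, which is independent of $\Pi$, the period is a non-central $L$-value of $\Pi$, so $\cL_\Pi(E)\neq0$ (Theorem \ref{thm:Lp}). Finally, Theorem \ref{thm:count} shows that any element which is non-zero at $E$ is non-zero at a positive proportion of $\cF$.

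\begin{remark}
The constant $c$ is not made explicit, and we do not prove an exact interpolation formula for $\cL_\Pi$. The deepest inputs are the endoscopic classification for quasi-split unitary groups and one direction of the Gan--Gross--Prasad conjecture for Fourier--Jacobi periods. They are stated in Theorem \ref{thm:inputs}, and some of their sources are preprints.
\end{remark}

We finish by recording the origin of the tools. Hermitian lifts were constructed by Ikeda \cite{Ike08} and Yamana \cite{Yam} (see also \cite{Tak}). We include a short construction in the form we need, by the method of \cite{IY}. The see-saw argument of Section \ref{sec:pullback} is the unitary analogue of one by Atobe \cite{Ato}, and Lemma \ref{lem:satake} is a version of the computations for Miyawaki lifts in \cite{Ike06,AK}. Applying $U_p\times U_p$ to the pullback of a $p$-adic family of lifts is the technique of Casazza and de Vera-Piquero \cite{CdVP} for Saito--Kurokawa lifts. Our section at $p$ is of the type used by B\"ocherer--Schmidt \cite{BS}. For $n=1$, the element $\cL_\Pi$ is akin to Loeffler's $p$-adic $L$-function over a universal deformation space \cite{Loe}. Counting automorphic forms through modules over Iwasawa algebras is an idea of Calegari--Emerton \cite{CE}, extended to non-normal level subgroups by Marshall \cite{Mar}.

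\section{Automorphic forms}

We write $\A$ for the adeles of $\Q$, $v$ for a place of $\Q$, and $[G]=G(\Q)\backslash G(\A)$. Let $\psi$ be the character of $\A/\Q$ with $\psi_\infty(x)=e^{2\pi ix}$, let $\Nm$ be the norm of $K/\Q$, and put $|\cdot|_K=|\Nm(\cdot)|$. Fix a unitary Hecke character $\mu$ of $K$, unramified above $p$, with $\mu|_{\A^\times}=\epsilon$ and $\mu_\infty(z)=z/|z|$. It exists because these conditions define a character of a closed subgroup of the idele class group.

\subsection{Classical modular forms}\label{sec:classical}

For $f\in\cF$, let $\tau_f$ be the associated unitary automorphic representation of $\GL_2(\A)$. We call $f$ {\em principal} if $\tau_{f,p}$ is a principal series. In that case every finite component of $\tau_f$ is a principal series $\alpha_v\times\chi_v\alpha_v^{-1}$. Here $\alpha_v$ is unitary, by temperedness, and we take it unramified for $v\neq p$. Such a choice $\alpha=(\alpha_v)_v$ is called a {\em parameter} of $f$. Setting $u_v=v^{(k-1)/2}\alpha_v(v)$, we have
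\begin{equation}\label{eq:av}
a_v(f)=u_v+\chi(v)v^{k-1}u_v^{-1}\qquad(v\neq p),
\end{equation}
where $\chi(v)=0$ if $v\mid C$.

Let $\eta$ be an idele class character of conductor $p$ and order $p-1$, and write $\eta(v)=\eta_v(v)$. Let $E\in M_k(Cp^2,\chi)$ be the Eisenstein series with eigenvalues $\eta(v)+\chi(v)\eta(v)^{-1}v^{k-1}$, which lie in $\Z_p$. We attach to it the parameter $\alpha^E_v=\eta_v|\cdot|_v^{(k-1)/2}$, so that \eqref{eq:av} holds with $u_v=\eta(v)$.

Let $\T_s$ be the $\Z_p$-algebra generated by the Hecke operators $T_v$, $v\neq p$, on $M_k(Cp^s,\chi)$, where $T_v$ means $U_v$ if $v\mid C$. The ring $\T=\varprojlim\T_s$ is compact. For $v\mid C$ the eigenvalues of $T_v$ divide a power of $v$, so $T_v\in\T^\times$. The eigenvalue of $\cL\in\T$ on an eigenform $f$ is denoted by $\cL(f)$.

\subsection{Unitary groups and theta functions}

Let $G_m=\mathrm U(m,m)$ be the unitary group of the matrix $\ww=\left(\begin{smallmatrix}0&-1_m\\1_m&0\end{smallmatrix}\right)$. Its Siegel parabolic subgroup $P_m=M_mN_m$ is generated by
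\[
\mm(a)=\begin{pmatrix}a&0\\0&(a^*)^{-1}\end{pmatrix},\qquad \nn(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix}\qquad(a\in\GL_m(K),\ b\in\Her_m).
\]
We write $\iota:G_a\times G_b\to G_{a+b}$ for the usual block embedding, and $g^\natural$ for the conjugate of $g$ by $\mathrm{diag}(1_m,-1_m)$. Put
\[
\delta_m=\ww\,\nn\begin{pmatrix}0&1_m\\1_m&0\end{pmatrix}\iota(\ww^{-1},1)\in G_{2m}(\Q).
\]
This element represents the open orbit of $G_m\times G_m$ on $P_{2m}\backslash G_{2m}$, and its stabiliser is $\{(g,g^\natural)\}$.

For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G_m(\R)$, put $j(g)=\det(g)\det(ci+d)^{-1}$. Let $\bK_m\simeq \mathrm U(m)\times \mathrm U(m)$ be the stabiliser of $i1_m$ in the Hermitian half-space $\mathfrak H_m$, with the factors ordered so that $j|_{\bK_m}$ has highest weight $(1,\dots,1;0,\dots,0)$. The complexified Lie algebra is $\mathfrak g_m=\mathfrak k\oplus\mathfrak p^+\oplus\mathfrak p^-$, and vectors killed by $\mathfrak p^-$ are called {\em holomorphic}. A holomorphic $\bK_m$-type of highest weight $\lambda$ has infinitesimal character
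\begin{equation}\label{eq:inf}
\bigl(\lambda_i+\tfrac12-i\,;\ \lambda_{m+i}+m+\tfrac12-i\bigr)_{1\leq i\leq m}.
\end{equation}
The {\em gaps} between consecutive entries are $\lambda_i-\lambda_{i+1}+1$ for $i\neq m$, and $\lambda_m-\lambda_{m+1}-2m+1$ in the middle.

The Jacobi group is $J_m=V_m\rtimes G_m\subset G_{m+1}$. Here $G_m$ is embedded by $\iota(\cdot,1)$, and the Heisenberg group $V_m$ is generated by
\[
\mathbf x(x)=\mm\begin{pmatrix}1_m&0\\x&1\end{pmatrix},\qquad \mathbf y(y,z)=\nn\begin{pmatrix}0&y^*\\y&z\end{pmatrix}\qquad(x,y\in K^m,\ z\in\Q).
\]
For $t\in\Q_{>0}$, let $\omega_t$ be the Weil representation of $J_m(\A)$ attached to $\psi(t\,\cdot)$ and $\mu$. It acts on Schwartz functions on $\A_K^m$. The element $\mathbf x(x)$ acts by translation, and
\[
\omega_t(\nn(b)\mm(a))\phi(x)=\psi(t\,xbx^*)\mu(\det a)|\det a|_K^{1/2}\phi(xa),\qquad
\omega_t(\mathbf y(y,z))\phi(x)=\psi(t(z+xy^*+yx^*))\phi(x).
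\]
At infinity we only use polynomial multiples of the Gaussian $e^{-2\pi t xx^*}$. We put $\theta_t(g,\phi)=\sum_{x\in K^m}\omega_t(g)\phi(x)$.

\subsection{Base change and Fourier--Jacobi periods}

The first two parts of the next theorem come from the endoscopic classification \cite{Mok}, completed by \cite{AGIKMS,HD} (see also \cite{Shin}). The third is one implication of \cite[Theorem 1.1]{BLX}, applied to the inverses of $\psi(t\,\cdot)$ and $\mu$.

\begin{theorem}\label{thm:inputs}
\begin{enumerate}
\item Every cuspidal representation of $G_m(\A)$ has an Arthur parameter $\boxplus_i\Pi_i[d_i]$, with $\Pi_i$ unitary cuspidal, compatible with its infinitesimal character and with base change at almost all places. The parameter is called {\em generic} if all $d_i=1$.
\item Let $\Pi'$ be a conjugate self-dual cuspidal representation of $\GL_{2m}(\A_K)$, with parameter $\bigoplus(z/\bar z)^{a_i}$ at infinity for distinct $a_i\in\frac12+\Z$. Then $\Pi'$ is the base change, at every place, of a cuspidal representation of $G_m(\A)$ whose archimedean component is a holomorphic discrete series.
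\item Let $\pi_1,\pi_2$ be cuspidal representations of $G_m(\A)$ with generic parameters $\Pi_1,\Pi_2$. If $\int_{[G_m]}\varphi_1(g)\varphi_2(g)\theta_t(g,\phi)\,dg\neq0$ for some $\varphi_i\in\pi_i$ and some $\phi$, then $L(1/2,\Pi_1\times\Pi_2\otimes\mu)\neq0$.
\end{enumerate}
\end{theorem}

A summand with $d_i\geq2$ produces two entries of the infinitesimal character which differ by $1$. Hence the parameter is generic whenever all gaps are at least $2$.

\section{Hermitian Ikeda lifts}\label{sec:lifts}

In this section $\alpha$ is either a parameter of a principal newform or $\alpha^E$. Fix a finite set $S$ of primes, with $p\notin S$, containing those where $K$ or $\mu$ ramifies. Primes outside $S\cup\{p\}$ are called {\em good}.

\subsection{Degenerate principal series}

Put $l_m=k+m-1$ and $\xi_{m,v}=(\alpha_v\circ\Nm)\mu_v^{l_m}$. For finite $v$, let $I_{m,v}$ be the space of smooth functions on $G_m(\Q_v)$ such that
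\[
\Phi(\nn(b)\mm(a)g)=\xi_{m,v}(\det a)|\det a|_K^{m/2}\Phi(g).
\]
At a good prime it contains the spherical vector $\Phi^\circ$, normalised by $\Phi^\circ(1)=1$. For positive definite $T\in\Her_m(\Q)$ we define the normalised Jacquet integral
\[
\cW_{T,v}(g,\Phi)=\alpha_v(\det T)^{-1}\,b_{m,v}\int_{\Her_m(\Q_v)}\Phi(\ww\nn(b)g)\psi_v(-\tr Tb)\,db.
\]
Here $b_{m,v}=\prod_{i=0}^{m-1}(1-\epsilon(v)^iv^{i-m}\xi_{m,v}(v))^{-1}$ for good $v$, and $b_{m,v}=1$ otherwise. The integral stabilises on large lattices (Lemma \ref{lem:growth}).

At infinity, let $I_{m,\infty}$ be the $\mathfrak g_m$-module generated by the function $j^{l_m}$. It lies in the degenerate principal series attached to $\alpha_\infty=|\cdot|^{(k-1)/2}$. We put
\begin{equation}\label{eq:Winf}
\cW_{T,\infty}(g,j^{l_m})=(\det T)^{(k-1)/2}j(g)^{l_m}e^{2\pi i\tr(T\,g(i1_m))},
\end{equation}
and extend this to $I_{m,\infty}$ by differentiation. For non-singular $T$, the archimedean Jacquet integral is entire in the inducing character \cite{Wal}. By Shimura's formulae \cite{Shi82}, on $I_{m,\infty}$ it vanishes unless $T>0$, and it then equals $(\det T)^{(k-1)/2}\cW_{T,\infty}$ up to a non-zero constant independent of $T$.

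At every place, a change of variables gives
\begin{equation}\label{eq:equiv}
\cW_{T,v}(\nn(b)\mm(a)g,\Phi)=\psi_v(\tr Tb)\,\mu_v^{l_m}(\det a)|\det a|_K^{m/2}\,\cW_{a^*Ta,v}(g,\Phi).
\end{equation}

\begin{lemma}\label{lem:siegel}
Let $v$ be good and $e=\mathrm{ord}_v\det T$. Then $\cW_{T,v}(1,\Phi^\circ)$ vanishes unless $T$ is $v$-integral, and equals $1$ if in addition $e=0$. If $m$ is even, there is $P_{T,v}\in\Z[1/v][X]$, independent of $\alpha$, such that
\[
v^{e(k-1)/2}\,\cW_{T,v}(1,\Phi^\circ)=P_{T,v}\bigl(u_v+\chi(v)v^{k-1}u_v^{-1}\bigr).
\]
\end{lemma}

\begin{proof}
For integral $T$ we have $\cW_{T,v}(1,\Phi^\circ)=\alpha_v(v)^{-e}F_v(T,\xi_{m,v}(v)v^{-m})$. Here $F_v(T,Y)\in\Z[Y]$ is the polynomial part of the Hermitian Siegel series, which is $1$ if $e=0$ (see \cite[\S13]{Shi97}, \cite[\S2]{Ike08}). For even $m$, the left hand side of the stated identity is thus
\[
(v^{k-1}/u_v)^e\,F_v\bigl(T,\epsilon(v)^{k-1}v^{1-k-m}u_v^2\bigr)\in\Z[1/v][u_v^{\pm1}].
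\]
By \cite[Lemma 2.2]{Ike08}, the function $X^{-e}F_v(T,v^{-m}X^2)$ is invariant under $X\mapsto\epsilon(v)X^{-1}$. Taking $X^2=\epsilon(v)^{k-1}v^{1-k}u_v^2$, this is invariance under $u_v\mapsto\chi(v)v^{k-1}u_v^{-1}$, and the claim follows.
\end{proof}

\subsection{The lift and its Fourier--Jacobi coefficients}

Let $I_m=I_{m,\infty}\otimes I_{m,\mathrm{fin}}$ be the restricted tensor product of the local spaces. For $\Phi\in I_m$, put $\cW_T=\prod_v\cW_{T,v}$ and
\[
F_\Phi(g)=\sum_{T>0}\cW_T(g,\Phi).
\]
We write $F_{\Phi,t}$ for the sum over those $T$ whose last diagonal entry is $t$.

\begin{proposition}\label{prop:lift}
Let $\alpha$ be a parameter of a principal newform $f$. Then $F_\Phi$ is a cusp form on $G_m(\A)$ for every $\Phi\in I_m$, and its restriction to $\iota(G_a\times G_{m-a})$ is cuspidal in each variable. Given $\Phi\in I_{m+1}$ and $t>0$, there are finitely many $\Phi_i\in I_m$ and $\phi_i$ such that
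\begin{equation}\label{eq:FJ}
F_{\Phi,t}(ug)=\sum_iF_{\Phi_i}(g)\,\theta_t(ug,\phi_i)\qquad(u\in V_m(\A),\ g\in G_m(\A)).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:growth}, the series converges absolutely to a function which is real analytic on $G_m(\R)$. It is left $P_m(\Q)$-invariant by \eqref{eq:equiv}.

Every positive matrix of size $m+1$ with last entry $t$ is uniquely of the form $a^*(T\oplus t)a$, with $T>0$ of size $m$ and $\mm(a)=\mathbf x(x)$. Hence $F_{\Phi,t}(g)=\sum_{T,x}\cW_{T\oplus t}(\mathbf x(x)g,\Phi)$, and \eqref{eq:FJ} follows from the local identity in Lemma \ref{lem:FJ} of the Appendix.

We prove automorphy by induction on the degree. The map $\Phi\mapsto F_\Phi$ commutes with $\mathfrak g_m$ and with $G_m(\A_{\mathrm{fin}})$, and $G_m(\R)$ is connected. So, for a given $\gamma\in G_m(\Q)$, it suffices to check that $F_\Phi(\gamma)=F_\Phi(1)$ for all $\Phi$.

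In degree one, the restriction of $\Phi_v$ to $\SL_2(\Q_v)$ extends to a vector in $\alpha_v\times\chi_v\alpha_v^{-1}$. For $g\in\SL_2(\Q_v)$, its Whittaker function at $\mathrm{diag}(t,1)g$ is $\chi_v(t)|t|_v^{1/2}\cW_{t,v}(g,\Phi_v)$. By \eqref{eq:Winf}, the same expression at infinity is a Whittaker function of the holomorphic discrete series of weight $k$. Thus $F_\Phi$ agrees on $\SL_2(\A)$ with a form in $\tau_f$. The groups $\SL_2(\Q)$ and $P_1(\Q)$ generate $G_1(\Q)$, which settles this case. In degree $m+1$, summing \eqref{eq:FJ} over $t$ gives invariance under $G_m(\Q)$, and this group generates $G_{m+1}(\Q)$ together with $P_{m+1}(\Q)$.

Only positive definite indices occur in the Fourier expansion of $F_\Phi$, at any $g$. So $F_\Phi$ is a sum of derivatives of holomorphic cusp forms. Diagonal blocks of positive definite matrices are positive definite, which gives the assertion about restrictions.
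\end{proof}

\section{On diagonal periods of the lifts}\label{sec:pullback}

In this section and the next, fix an admissible $\Pi$ on $\GL_{2n}(\A_K)$, and put $G=G_n$ and $l=l_{2n}$. The numbers $w_i+l/2$ are distinct and lie in $\frac12+\Z$. By Theorem \ref{thm:inputs}, $\Pi\otimes\mu^l$ is the base change of a cuspidal representation $\pi$ of $G(\A)$, with $\pi_\infty$ holomorphic and $\pi_p$ unramified. We enlarge $S$ so that $\pi$ is spherical at all good primes, and we realise $\pi^\vee$ as the complex conjugate of $\pi$.

By \eqref{eq:inf} and Definition \ref{def:adm}, the lowest $\bK_n$-type of $\pi_\infty$ is
\[
\rho=(l+a_1,\dots,l+a_n;-b_n,\dots,-b_1),\qquad a_1\geq\dots\geq a_n\geq0,\quad b_1\geq\dots\geq b_n\geq0.
\]
Let $\rho'$ be obtained by exchanging the $a_i$ and the $b_i$. All gaps of $\rho$ and $\rho'$ are at least $2$. For both types, the sum of the first $n$ entries minus the sum of the last $n$ is
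\[
|\rho|:=n^2+|w_1|+\dots+|w_{2n}|.
\]
For $\Phi\in I_{2n,v}$, the local doubling integral is the operator
\[
Z_v(\Phi)=\int_{G(\Q_v)}\Phi(\delta_n\iota(x,1))\,\pi_v^\vee(x)\,dx.
\]

\begin{lemma}\label{lem:arch}
There is a $\bK_n\times\bK_n$-subspace $\cE\simeq\rho\boxtimes\rho'$ of $I_{2n,\infty}$, holomorphic for $G\times G$, and a vector $e_0\in\cE$ such that $Z_\infty(e_0)$ converges absolutely and is non-zero.
\end{lemma}

\begin{proof}
This is the argument of \cite{JSLi}. Let $\Omega$ be the $l$-th tensor power of the archimedean Weil representation, that is, the one for the dual pair with the compact group $\mathrm U(l)$. In degree $2n$, the map $\phi\mapsto(g\mapsto\Omega(g)\phi(0))$ takes values in $I_{2n,\infty}$, because the $\mathrm U(l)$-coinvariants are generated by the Gaussian. Since $l\geq2n$, in degree $n$ the representation $\Omega$ contains a copy of $\pi_\infty$ \cite{KV}.

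For $\phi_1,\phi_2$ in the lowest $\bK_n$-type of this copy, let $e$ be the image of $\phi_1\otimes\bar\phi_2$. We have $\Omega(y^\natural)\bar\phi_2=\det(y)^l\,\overline{\Omega(y)\phi_2}$, so $\bar\phi_2$ is holomorphic of type $\rho'$. Moreover, $e(\delta_n\iota(x,1))$ is a non-zero constant times the matrix coefficient $\langle\Omega(x)\phi_1,\phi_2\rangle$. These vectors $e$ span the required space, and the last assertion is Schur orthogonality for the discrete series $\pi_\infty$.
\end{proof}

For a function $F$ on $G_{2n}(\A)$, write $\varpi F=F\circ\iota$ for its pullback to $G\times G$. Given $\varphi\in\pi^\vee$ and $\varphi'\in\pi$, we define the period of an automorphic form $H$ on $G\times G$ by
\[
\cP(H)=\int_{[G]}\int_{[G]}H(x,y^\natural)\,\varphi(x)\varphi'(y)\,\mu^{-l}(\det y)\,dx\,dy.
\]

\begin{theorem}\label{thm:period}
Let $\alpha$ be a parameter of a principal newform $f$, and let $\Phi\in\cE\otimes I_{2n,\mathrm{fin}}$. If $\cP(\varpi F_\Phi)\neq0$, then $L(1/2,\Pi\times f_K)\neq0$.
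\end{theorem}

We will deduce this from two lemmas. For $\Phi'\in I_{2n-1}$ and a cusp form $\varphi''$ on $G_{n-1}$, put
\[
\Psi(\Phi',\varphi'')(x)=\int_{[G_{n-1}]}F_{\Phi'}(\iota(x,y))\varphi''(y)\,dy,
\]
with no integration if $n=1$. This is a cusp form on $G$. Indeed, it is bounded and cuspidal by Proposition \ref{prop:lift}. It is finite under the centre of the enveloping algebra of $\mathfrak g_n$, which preserves the finite-dimensional eigenspaces of the centre of $\bK_{2n-1}$ in $I_{2n-1,\infty}$.

\begin{lemma}\label{lem:seesaw}
Under the hypotheses of Theorem \ref{thm:period}, there are a cuspidal representation $\pi''$ of $G_{n-1}(\A)$ with generic parameter, a form $\varphi''\in\pi''$, and data $\Phi'$, $t$, $\phi'$ such that
\[
\int_{[G]}\Psi(\Phi',\varphi'')(x)\,\varphi(x)\,\theta_t(x,\phi')\,dx\neq0.
\]
\end{lemma}

\begin{proof}
By linearity we may assume that $\Phi=e_1\otimes e_2\otimes\Phi_{\mathrm{fin}}$, with $e_1\in\rho$ and $e_2\in\rho'$. As $e_2$ varies, the functions
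\[
g_{e_2}(y)=\int_{[G]}F_{e_1\otimes e_2\otimes\Phi_{\mathrm{fin}}}(\iota(x,y))\varphi(x)\,dx
\]
make up a non-zero holomorphic form of type $\rho'$. After translating $\Phi_{\mathrm{fin}}$, we may assume that it is non-zero on $G(\R)$. It then corresponds to a non-zero modular form $\mathbf g:\mathfrak H_n\to W$, where $W$ is the dual of $\rho'$, viewed as an irreducible representation of $\GL_n(\C)^2$.

The values of $\mathbf g$ span $W$. Indeed, modularity under the elements $\mm(a)$ shows that their span is stable under a congruence subgroup of $\SL_n(\cO_K)$, which is Zariski dense in $\SL_n(\C)^2$. On $J_{n-1}(\R)$, the automorphy factor takes values in a parabolic subgroup with Levi factor $(\GL_{n-1}\times\GL_1)^2$. Let $W_0$ be the space of coinvariants of $W$ under its unipotent radical. It is irreducible, and its highest weight for $\GL_{n-1}^2$ is obtained by deleting one extreme entry from each half of that of $W$.

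The projection of $\mathbf g$ to $W_0$ is non-zero. One of its Fourier--Jacobi coefficients, of some index $t>0$, is therefore a non-zero holomorphic Jacobi form of weight $W_0$. Consider its theta decomposition. For some $e_2$, the $t$-th Fourier--Jacobi coefficient of $g_{e_2}$ is a non-zero sum
\[
\sum_ih_i(y)\,\theta_t(uy,\phi_i)\qquad(uy\in J_{n-1}(\A)),
\]
with linearly independent $\phi_i$, and with $h_i$ holomorphic of type $W_0^\vee\otimes j^{-1}$. By \eqref{eq:inf}, the gaps within each half of this type are among those of $\rho'$, and the middle gap is larger than that of $\rho'$. So all gaps are at least $2$.

On the other hand, \eqref{eq:FJ} expresses the same coefficient as a finite sum of terms
\[
\theta_t(uy,\phi'')\int_{[G]}F_{\Phi'}(\iota(x,y))\,\theta_t(x,\phi')\,\varphi(x)\,dx.
\]
The function $u\mapsto\theta_t(uy,\phi'')$ determines $\phi''$. Hence each $h_i$ is a linear combination of these integrals, and in particular it is cuspidal. Take $h_i\neq0$, and a vector $\varphi''$ in an irreducible cuspidal representation $\pi''$ with $\int h_i\varphi''\neq0$. The gaps of $\pi''$ are at least $2$, so its parameter is generic. Exchanging the two integrations finishes the proof.
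\end{proof}

\begin{lemma}\label{lem:satake}
Let $\pi''$ have generic parameter $\Pi''$, and let $\varphi''\in\pi''$. Then every irreducible constituent of the representation generated by $\Psi(\Phi',\varphi'')$ has the generic parameter $(f_K\otimes\mu^{l-1})\boxplus(\Pi''\otimes\mu^{2l-2})$.
\end{lemma}

\begin{proof}
Let $v$ be a good prime at which all data are spherical, and put $\xi=\xi_{2n-1,v}$. Let $Q\subset G$ be the stabiliser of the first coordinate line, with Levi factor $K_v^\times\times G_{n-1}$ and modulus character $\Delta_Q(a,q_0)=|a|_K^{2n-1}$. The element $\delta'=\iota(1,\delta_{n-1})$, with $1\in G_1$, represents the open dense orbit of $G\times G_{n-1}$ on $P_{2n-1}\backslash G_{2n-1}$. If $q\in Q$ has Levi component $(a,q_0)$, the function $\Theta(x,y)=\Phi^\circ(\delta'\iota(x,y))$ satisfies
\[
\Theta(qx,q_0^\natural y)=\xi(a)\,\Delta_Q(q)^{1/2}\,\mu^{l-1}(\det q_0)\,\Theta(x,y).
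\]

Let $h$ be a spherical Hecke operator of $G(\Q_v)$. Let $h_\xi$ be its Satake transform along $Q$, evaluated at $\xi$, and put $h'(y)=h_\xi(y^\natural)\mu^{l-1}(\det y)$. By the Iwasawa decomposition, applying $h$ to $\Theta$ in the first variable and setting $x=1$ gives $h'*\Theta(1,\cdot)$. This equals $\Theta(1,\cdot)*h'$, since both functions are bi-invariant under $G_{n-1}(\Z_v)$. By equivariance and density of the orbit, the action of $h$ on $\Phi^\circ$ through $G$ coincides with right convolution by $h'$ through $G_{n-1}$.

Consequently $\Psi(\Phi',\varphi'')$ has the Hecke eigenvalues of $\mathrm{Ind}_Q^G\bigl(\xi\boxtimes(\pi_v''\otimes\mu^{l-1}\circ\det)^\natural\bigr)$. Now $\xi\boxplus(\xi^c)^{-1}$ is the local component of $f_K\otimes\mu^{l-1}$, so the stated isobaric sum is a weak base change. All its cuspidal constituents are unitary. By uniqueness of isobaric decompositions \cite{JS81}, it is the Arthur parameter, which is therefore generic.
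\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:period}]
By the two lemmas, $\pi^\vee$ has a non-zero Fourier--Jacobi period against a cuspidal representation with the parameter of Lemma \ref{lem:satake}. The parameter of $\pi^\vee$ is $\Pi^\vee\otimes\mu^{-l}$, so Theorem \ref{thm:inputs} gives
\[
L(1/2,\Pi^\vee\times f_K)\,L(1/2,\Pi^\vee\times\Pi''\otimes\mu^{l-1})\neq0.
\]
Both factors are holomorphic at $1/2$, so the first is non-zero. It equals $L(1/2,\Pi\times f_K)$, because $\Pi^\vee\simeq\Pi^c$ and $f_K$ is Galois invariant.
\end{proof}

\section{The \texorpdfstring{$p$}{p}-adic variation of the period}\label{sec:padic}

We now package the periods of all principal newforms into one element of $\T$.

\begin{theorem}\label{thm:Lp}
There is $\cL_\Pi\in\T$ such that $\cL_\Pi(E)\neq0$, and such that $\cL_\Pi(f)=0$ for every principal $f\in\cF$ with $L(1/2,\Pi\times f_K)=0$.
\end{theorem}

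\subsection{Test vectors}

Given $\Xi\in C_c^\infty(\Her_{2n}(\Q_v))$, let $\Phi[\Xi]\in I_{2n,v}$ be the section supported on the big cell with $\Phi[\Xi](\ww\nn(b))=\Xi(b)$. For $v\in S\cup\{p\}$ we have $\cW_{T,v}(1,\Phi[\Xi])=\alpha_v(\det T)^{-1}\hat\Xi(T)$, where $\hat\Xi$ is the Fourier transform. The element $\delta_n\iota(x,1)$ lies in the big cell exactly when $x$ does. For $x=\nn(b_2)\ww\mm(a)\nn(b_1)$, multiplying out gives
\begin{equation}\label{eq:cell}
\Phi[\Xi](\delta_n\iota(x,1))=\xi_{2n,v}(\det a^*)^{-1}|\det a|_K^{-n}\ \Xi\begin{pmatrix}b_1&a^{-1}\\(a^*)^{-1}&b_2\end{pmatrix}.
\end{equation}

We choose $\Phi_\alpha=\otimes_v\Phi_{\alpha,v}\in I_{2n,\mathrm{fin}}$ and $\varphi=\otimes_v\varphi_v\in\pi^\vee$ as follows.
\begin{itemize}
\item At good primes both vectors are spherical. At infinity we take $\varphi_\infty$ with $Z_\infty(e_0)\varphi_\infty\neq0$.
\item For $v\in S$, take any $\varphi_v\neq0$. Put $\Phi_{\alpha,v}=\Phi[\Xi_v]$, where $\Xi_v$ is the characteristic function of a small neighbourhood of $\left(\begin{smallmatrix}0&1_n\\1_n&0\end{smallmatrix}\right)$, independent of $\alpha$. By \eqref{eq:cell}, $Z_v(\Phi_{\alpha,v})\varphi_v$ is then a positive multiple of $\pi_v^\vee(\ww)\varphi_v$.
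\item At $p$, put $\cO_p=\cO_K\otimes\Z_p$ and
\[
\mathcal X=\left\{\begin{pmatrix}T_1&R\\R^*&T_2\end{pmatrix}:T_1,T_2\in\Her_n(\Z_p),\ R\in p^{-1}\GL_n(\cO_p)\right\}.
\]
We take $\Phi_{\alpha,p}=\Phi[\Xi_p]$ with $\hat\Xi_p(T)=\alpha_p(\det T)1_{\mathcal X}(T)$. The vector $\varphi_p$ is fixed in Lemma \ref{lem:p}.
\end{itemize}
Note that $\det T\in p^{-2n}\Z_p^\times$ on $\mathcal X$. The purpose of the last choice is that $\cW_{T,p}(1,\Phi_{\alpha,p})=1_{\mathcal X}(T)$ does not depend on $\alpha$.

Since $\alpha_v$ is unramified for $v\ne p$, there is an open compact subgroup $\cU^p\subset G(\A^p_{\mathrm{fin}})$, maximal at the good primes, such that $\iota(\cU^p\times\cU^p)$ fixes every $\Phi_\alpha$. Let $\Gamma_0(p^r)\subset G(\Z_p)$ be the inverse image of $P_n(\Z/p^r)$. By \eqref{eq:equiv}, $\Phi_{\alpha,p}$ is fixed by $\iota(P_n(\Z_p)\times P_n(\Z_p))$. It is therefore fixed by $\iota(\Gamma_0(p^r)\times\Gamma_0(p^r))$ for some $r$, which depends on $\alpha$.

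Choose $h\geq1$ so that the prime-to-$p$ finite part of $z=\mm(p^h1_n)\in G(\Q)$ lies in $\cU^p$. On any smooth representation of $G(\Q_p)$, define
\[
U\varphi=p^{h|\rho|}\int_{N_n(\Z_p)}\nu z\cdot\varphi\ d\nu,
\]
where the measure has total mass one.

\begin{lemma}\label{lem:p}
Let $\alpha=\alpha^E$. The function $x\mapsto\Phi_{\alpha,p}(\delta_n\iota(x,1))$ is a non-zero multiple of the characteristic function of $\Gamma_0(p)\ww\Gamma_0(p)=N_n(\Z_p)\ww P_n(\Z_p)$. There is a $\Gamma_0(p)$-invariant vector $\varphi_p\in\pi_p^\vee$ such that $Z_p(\Phi_{\alpha,p})\varphi_p$ is a non-zero eigenvector of $U$ with eigenvalue $u_\Pi^h$.
\end{lemma}

\begin{proof}
On $\mathcal X$ we have $\det(pT)\equiv(-1)^n\Nm\det(pR)\pmod p$. So $\hat\Xi_p$ is a constant times $\eta_p(\Nm\det pR)1_{\mathcal X}$. Extend a non-trivial character of $\GL_n(\mathbf F_p)$ by zero to all matrices. Its Fourier transform is a non-zero multiple of the inverse character, again extended by zero, because a singular matrix is fixed by elements of arbitrary determinant. Applying this to both factors of $\cO_p\simeq\Z_p^2$, we find that $\Xi_p\left(\begin{smallmatrix}b_1&Y\\Y^*&b_2\end{smallmatrix}\right)$ is supported on $b_i\in\Her_n(\Z_p)$, $Y\in\GL_n(\cO_p)$. There it is a non-zero constant times $\eta_p(\Nm\det Y)^{-1}$. The first assertion now follows from \eqref{eq:cell}.

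Identify $G(\Q_p)$ with $\GL_{2n}(\Q_p)$. In the Iwahori--Hecke algebra, the operator $T_{w_0}$ of the longest Weyl element is invertible, and it commutes with the idempotent of $\Gamma_0(p)$. Their product is a non-zero multiple of $[\Gamma_0(p)\ww\Gamma_0(p)]$. So $Z_p(\Phi_{\alpha,p})$ is invertible on $(\pi_p^\vee)^{\Gamma_0(p)}$.

This space surjects onto the $M_n(\Z_p)$-invariants of the unnormalised Jacquet module, on which $U$ acts as $p^{h|\rho|}z$. Being generic and unramified, $\pi_p^\vee$ is a full principal series. Hence $p^{-hn^2}(\gamma_1\cdots\gamma_n/\gamma_{n+1}\cdots\gamma_{2n})^h$ is an eigenvalue of $z$ there, and $u_\Pi^h$ is an eigenvalue of $U$. We take for $\varphi_p$ the preimage of an eigenvector.
\end{proof}

\subsection{Fourier coefficients of pullbacks}

Let $\cM_r$ be the space of $\bK_n\times\bK_n$-equivariant maps from $\cE$ to holomorphic automorphic forms on $G\times G$ of level $(\cU^p\Gamma_0(p^r))^2$. It is finite-dimensional. Let $T_1,T_2\in\Her_n(\Q)$ be $p$-integral, let $e\in\cE$, and let $x=(x_1,x_2)\in M_n(\A_{\mathrm{fin}})^2$ be trivial at $S\cup\{p\}$. For $\bF\in\cM_r$, put
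\[
a(T_1,T_2,x,e;\bF)=\exp(2\pi\tr(T_1+T_2))\int_{[\Her_n]^2}\bF(e)(\nn(b_1)x_1,\nn(b_2)x_2)\,\psi(-\tr(T_1b_1+T_2b_2))\,db_1db_2.
\]
These coefficients determine $\bF$. Indeed, the elements $x$ meet every connected component of the underlying Shimura variety, by strong approximation for $\mathrm{SU}(n,n)$, weak approximation for $\mathrm U(1)$ and Hilbert's Theorem 90.

\begin{lemma}\label{lem:U}
The operator $\bU=U\times U$ maps $\cM_r$ to $\cM_{\max(1,r-2h)}$, and
\[
a(T_1,T_2,x,e;\bU\bF)=a(p^{2h}T_1,p^{2h}T_2,x,e;\bF).
\]
\end{lemma}

\begin{proof}
The first claim follows from the Iwahori factorisation. For the second, write the $p$-component of $z$ as the rational element $z$ times the inverse of its other components, and note that $z$ is central in $M_n$. In each variable, the rational element replaces $T_i$ by $p^{2h}T_i$, and the prime-to-$p$ finite part acts trivially. By holomorphy, the Fourier coefficient of index $T$ at $\mm(y1_n)$, $y\in\R_{>0}$, is proportional to $y^{|\rho|}\exp(-2\pi y^2\tr T)$. Taking $y=p^{-h}$ gives the formula.
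\end{proof}

If $\alpha$ is a parameter of a principal newform, then $\bF_\alpha(e)=\varpi F_{e\otimes\Phi_\alpha}$ defines an element of some $\cM_r$. Differentiating \eqref{eq:Winf} produces polynomials $Q_e$ in the entries of $T$, independent of $\alpha$, such that
\begin{equation}\label{eq:coef}
a(T_1,T_2,x,e;\bF_\alpha)=\sum_TQ_e(T)\,(\det T)^{(k-1)/2}\prod_{v<\infty}\cW_{T,v}(\iota(x)_v,\Phi_{\alpha,v}).
\end{equation}
The sum is finite, and runs over the $T>0$ with diagonal blocks $T_1,T_2$.

\subsection{The Eisenstein point}

\begin{proposition}\label{prop:eis}
For $\alpha=\alpha^E$, some $\cM_r$ contains an element $\bF_\alpha$ whose coefficients are given by \eqref{eq:coef}. For a suitable $\varphi'\in\pi$, there is $c_E\neq0$ such that
\[
\cP(\bU^j\bF_\alpha(e_0))=c_E\,u_\Pi^{2hj}\qquad\text{for all }j\geq0.
\]
\end{proposition}

\begin{proof}
In this case $\xi_{2n}$ is a Hecke character. Twist it by $|\cdot|_K^s$, keeping the functions $\Xi_v$ fixed for $v\in S\cup\{p\}$. Form the Siegel Eisenstein series $\mathbf E(g,s)$ on $G_{2n}$, using any holomorphic family of sections at infinity. We normalise it by the product of the factors $b_{2n,v}$, which converges absolutely near $s=0$ since $k\geq2$.

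If $g_p=1$, only the big cell contributes to $\mathbf E(g,s)$. Its Fourier coefficients at $g$ are then products of Jacquet integrals. They vanish for $T\notin\mathcal X$, and in particular for singular $T$, and they are holomorphic at $s=0$. If $\mathbf E$ had a pole there, its leading coefficient would vanish whenever $g_p=1$. It would then vanish identically, since $G_{2n}(\Q)$ is dense in $G_{2n}(\Q_p)$. So $\mathbf E(\cdot,0)$ is defined, and it depends equivariantly on the archimedean section at $s=0$. Taking this section in $\cE$, pulling back and rescaling by a constant, we obtain $\bF_\alpha$.

By the doubling identity and the unramified computation (\cite{GPSR}, \cite[Theorem 3.1]{JSLi}), $\cP(\bF_\alpha(e_0))$ is a non-zero constant times
\[
L^{S\cup\{p\}}\bigl(k/2,\Pi^\vee\otimes(\eta\circ\Nm)\bigr)\cdot\langle Z\varphi,\varphi'\rangle,\qquad Z=Z_\infty(e_0)\prod_{v\in S\cup\{p\}}Z_v(\Phi_{\alpha,v}).
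\]
We may specialise the local integrals at $s=0$. The finite ones have compact support, and the archimedean one converges for $\mathrm{Re}(s)\geq0$ because $j(\delta_n\iota(x,1))$ is bounded. The $L$-value is non-zero, since $k/2\geq1$ \cite{JS76,JS81}. By our choices, $Z\varphi$ is non-zero and $\Gamma_0(p)$-invariant. So there is a $\Gamma_0(p)$-invariant $\varphi'$ with $\langle Z\varphi,\varphi'\rangle\neq0$.

Write $z$ also for its $p$-component. Applying $\bU^j$ replaces $\langle Z\varphi,\varphi'\rangle$ by $p^{2hj|\rho|}\langle Zz^{-j}\varphi,z^{-j}\varphi'\rangle$. For $i\geq0$, the vectors $z^{-i}\varphi$ and $z^{-i}\varphi'$ are $P_n(\Z_p)$-invariant. Between such vectors, Lemma \ref{lem:p} lets us replace $Z_p$ by a fixed multiple of $\ww$. Since $\ww z^{-j}=z^j\ww$, we get
\[
p^{2hj|\rho|}\langle Zz^{-j}\varphi,z^{-j}\varphi'\rangle=p^{2hj|\rho|}\langle Z\varphi,z^{-2j}\varphi'\rangle=\langle U^{2j}Z\varphi,\varphi'\rangle=u_\Pi^{2hj}\langle Z\varphi,\varphi'\rangle.\qedhere
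\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Lp}]
On the finite-dimensional space $\cM_1$, the functional $\bF\mapsto\cP(\bF(e_0))$ is a finite linear combination of Fourier coefficients. By Lemma \ref{lem:U}, for each $\alpha$ and all $j$ large enough in terms of $\alpha$,
\begin{equation}\label{eq:finite}
\cP(\bU^j\bF_\alpha(e_0))=\sum_ic_i\,a(p^{2hj}T_{1,i},p^{2hj}T_{2,i},x_i,e_i;\bF_\alpha).
\end{equation}
The finitely many data indexed by $i$ depend neither on $j$ nor on $\alpha$.

Expand the right hand side using \eqref{eq:coef}, and distribute $(\det T)^{(k-1)/2}$ among the primes. The resulting local factors are as follows.
\begin{itemize}
\item At $p$, the factor is $p^{-n(k-1)}1_{\mathcal X}(T)$.
\item At $v\in S$, it is $(v^{k-1}/u_v)^{\mathrm{ord}_v\det T}\,\hat\Xi_v(T)$, and $\hat\Xi_v$ takes finitely many values.
\item At a good prime, it is a polynomial over $\Z[1/v]$ in the eigenvalue \eqref{eq:av}, by \eqref{eq:equiv} and Lemma \ref{lem:siegel}. This holds up to a constant which depends only on $x_i$ and equals $1$ for almost all $v$.
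\end{itemize}
Moreover, the polynomials $Q_{e_i}$ are $p$-adically bounded on $\mathcal X$. Only finitely many complex constants are involved, and under $\C\simeq\bar\Q_p$ they lie in a finite extension of $\Q_p$, with ring of integers $\cO$.

It follows that there is $A$, independent of $j$, such that $p^A$ times the right hand side of \eqref{eq:finite} is the value at $\alpha$ of an element $B_j$ of
\[
\T'=(\T\otimes_{\Z_p}\cO)[u_v:v\in S']\big/\bigl(u_v^2-T_vu_v+\chi(v)v^{k-1}\bigr)_{v\in S'},\qquad S'=\{v\in S:v\nmid C\}.
\]
Here $u_v$ stands for $T_v$ if $v\mid C$, and all $u_v$ with $v\in S$ are units of $\T'$. Define
\[
\cL_j=\mathrm{Tr}_{\T'/\T\otimes\cO}\Bigl(B_j\prod_{v\in S'}\bigl(u_v-\chi(v)\eta(v)^{-1}v^{k-1}\bigr)\Bigr).
\]
At an eigenform, this trace is the sum over all choices of roots $u_v$, $v\in S'$.

Let $f$ be principal with $L(1/2,\Pi\times f_K)=0$. Each choice of roots comes from a parameter $\alpha$ of $f$, and $\bU^j\bF_\alpha(e_0)$ is of the form $\varpi F_\Phi$ with $\Phi\in\cE\otimes I_{2n,\mathrm{fin}}$. Theorem \ref{thm:period} therefore gives $\cL_j(f)=0$ for large $j$.

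At $E$, the product over $S'$ is non-zero for the choice $u_v=\eta(v)$ and kills all the others. By Proposition \ref{prop:eis}, for large $j$ the value $\cL_j(E)$ is a fixed non-zero multiple of the unit $u_\Pi^{2hj}$.

By compactness, the sequence $(\cL_j)$ has a limit point $\cL\in\T\otimes\cO$. It is non-zero at $E$ and vanishes at every $f$ as above. Let $\cL_\Pi\in\T$ be its norm. This is a multiple of $\cL$, so it vanishes at the same newforms. It is non-zero at $E$, because the eigenvalues of $E$ lie in $\Z_p$.
\end{proof}

\section{A positive proportion of newforms}\label{sec:count}

It remains to count the newforms at which an element of $\T$ does not vanish.

\begin{theorem}\label{thm:count}
\begin{enumerate}
\item If $\cL\in\T$ and $\cL(E)\neq0$, then for large $s$ there are $\gg p^s$ principal $f\in\cF(s)$ with $\cL(f)\neq0$.
\item There is $\cL_0\in\T$ with $\cL_0(E)\neq0$ and the following property. For every $\cL\in\T$ with $\cL(E)\neq0$, there are $\ll_{\cL}p^{s/2}$ principal $f\in\cF(s)$ with $\cL_0(f)\neq0$ and $\cL(f)=0$.
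\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cF^\circ$ be the set of principal $f\in\cF$ with $\cL_0(f)\neq0$. Apply the first part of Theorem \ref{thm:count} to $\cL_0$, and the second part to the element $\cL_\Pi$ of Theorem \ref{thm:Lp}.
\end{proof}

To prove Theorem \ref{thm:count} we use completed homology. Let $\mathcal G=\mathrm{PGL}_2(\Z_p)$, let $\cK_r$ be the kernel of reduction modulo $p^{r+1}$, and put $\cK=\cK_0$. The group $\cK$ is uniform of dimension $3$, and $\Lambda=\Z_p[[\cK]]$ is a local noetherian domain \cite{Laz}. Let $\Gamma=\Gamma_0(C)\subset\SL_2(\Z)$ and $V=\Sym^{k-2}\Z_p^2\otimes\chi$. For an open subgroup $\cU\subset\cK$, put
\[
H(\cU)=H_1(\Gamma,V\otimes\Z_p[\mathcal G/\cU]),\qquad \tilde H=\varprojlim_{\cU}H(\cU).
\]

The group $\Gamma$ acts on the tree of $\SL_2(\Z)$, with finite quotient and with stabilisers of order prime to $p$. So there is a map $C_1\to C_0$ of finite free right $\Lambda$-modules with kernel $\tilde H$, such that $H(\cU)$ is the kernel of the induced map on $\cU$-coinvariants. In particular, we have compatible inclusions
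\begin{equation}\label{eq:free}
\tilde H\subset\Lambda^d,\qquad H(\cU)\subset\Z_p[\cK/\cU]^d.
\end{equation}
The cokernel $\tilde H_0$ of $C_1\to C_0$ is finitely generated over $\Z_p$, since the closure of $\Gamma$ in $\mathcal G$ is open. The cokernel of $\tilde H\to H(\cU)$ is $H_1(\cU,\tilde H_0)$. By Lazard's comparison with Lie algebra homology and Whitehead's lemma for $\mathfrak{sl}_2$, this group is finite. Thus
\begin{equation}\label{eq:surj}
\tilde H\otimes\Q_p\longrightarrow H(\cU)\otimes\Q_p\quad\text{is surjective.}
\end{equation}

By the Eichler--Shimura isomorphism, $H(\cU)\otimes\bar\Q_p$ is the sum of an Eisenstein part and of one eigenspace of dimension $2\dim\tau_{f,p}^{\cU}$ for each $f\in\cF$. The Hecke action extends to $\T$, and on $\tilde H$ it commutes with $\Lambda$. The eigensystem of $E$ occurs in $H(\cK)$, because the characters of $E$ have conductor $p$ at $p$.

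\begin{proof}[Proof of Theorem \ref{thm:count}]
(1) By \eqref{eq:surj}, there is $x\in\tilde H$ such that $\cL x$ has non-zero image in $H(\cK)$. By \eqref{eq:free}, some coordinate $\lambda\in\Lambda$ of $\cL x$ has non-zero augmentation. Let $\mathcal N$ be the upper unipotent subgroup of $\cK$, and put $\cU_r=\mathcal N\cK_r$. The module $\cL H(\cU_r)$ contains the image of $\cL x\Lambda$, which projects onto $\lambda\Z_p[\cK/\cU_r]$. Lemma \ref{lem:rank} in the Appendix then gives $c_1>0$ such that
\begin{equation}\label{eq:rank}
\mathrm{rank}_{\Z_p}\,\cL H(\cU_r)\geq c_1p^{2r}\qquad\text{for large }r.
\end{equation}

Decompose $H(\cU_r)\otimes\bar\Q_p$ under $\mathrm{diag}(\Z_p^\times,1)$, according to the characters $\nu$ modulo $p^{r+1}$. After twisting, the $\nu$-part is the weight $k$ homology of $\Gamma_0(Cp^{r+2})$ with a nebentypus. It has dimension $O(p^r)$, and its Eisenstein part has dimension $O(p^{r/2})$. The $\nu$-part of $\tau_{f,p}^{\cU_r}$ is the space of vectors of level $p^{r+2}$ in $\tau_{f,p}\otimes\nu^{-1}$.

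Write $\mathfrak c(\cdot)$ for the exponent of a conductor. The characters with $\mathfrak c(\nu)\leq r-B$ contribute $O(p^{2r-B})$ dimensions. So we can fix $B$ such that, for large $r$, the cuspidal parts with $\mathfrak c(\nu)>r-B$ contribute at least $\frac12c_1p^{2r}$ to \eqref{eq:rank}.

Suppose that $f$ occurs in such a part, with $r$ large. The representation $\tau_{f,p}\otimes\nu^{-1}$ has conductor exponent at most $r+2$. That of its central character is $\mathfrak c(\nu^2)=\mathfrak c(\nu)>(r+2)/2$. This is impossible for a discrete series representation \cite[Proposition 3.4]{Tun}, so $f$ is principal. We then have
\[
\mathfrak c(\alpha_p\nu^{-1})+\mathfrak c(\alpha_p^{-1}\nu^{-1})\leq r+2.
\]
One of the two terms exceeds $r-B$, so the other is at most $B+1$. Hence $\mathfrak c(\alpha_p)\leq r+1$, which means that $f\in\cF(2r+2)$. It also follows that a given $f$ occurs for at most $2p^{B+1}$ such characters $\nu$, each time with multiplicity at most $2(B+2)$. There are therefore $\gg p^{2r}$ principal $f\in\cF(2r+2)$ with $\cL(f)\neq0$.

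(2) Among the elements of $\T$ which are non-zero at $E$, choose $\cL_0$ so that $\cL_0\tilde H$ has minimal $\Lambda$-rank. If $\cL(E)\neq0$, minimality shows that
\[
Y=\cL_0\tilde H/\cL\cL_0\tilde H
\]
is a finitely generated torsion $\Lambda$-module. By a theorem of Harris (\cite{Har}, see also \cite{CE}), its $\cK_r$-coinvariants have $\Z_p$-rank $O(p^{2r})$. By \eqref{eq:surj}, the same bound holds for $\cL_0H(\cK_r)/\cL\cL_0H(\cK_r)$. Each principal $f\in\cF(2r+2)$ with $\cL_0(f)\neq0$ and $\cL(f)=0$ contributes $2\dim\tau_{f,p}^{\cK_r}=2p^r(p+1)$ to this rank. So there are $O(p^r)$ such forms.
\end{proof}

\appendix

\section{Local computations for Sections \ref{sec:lifts} and \ref{sec:count}}

We collect here three lemmas whose proofs were postponed. The first follows an argument of Karel \cite{Kar}.

\begin{lemma}\label{lem:growth}
For finite $v$, the integral defining $\cW_{T,v}$ stabilises on large lattices, uniformly under unramified twists of $\xi_{m,v}$. If all $\alpha_v$ are unitary and $\Phi\in I_{m,\mathrm{fin}}$, then $\prod_{v<\infty}\cW_{T,v}(1,\Phi)$ is supported on a lattice, and is $O((\det T)^A)$ for some $A$.
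\end{lemma}

\begin{proof}
Smoothness of $\Phi$ confines $T$ to a lattice. The function $b\mapsto\Phi(\ww\nn(b))$ is invariant under $b\mapsto aba^*$ for $a$ close to $1$. On the set where $\|b\|=B$, with $B$ large, average over $a=1+x$ with $\|x\|\ll B^{-1/2}$. The term of $\psi_v(\tr Taba^*)$ which is quadratic in $x$ is then trivial. The linear term makes the average vanish unless $\|bT\|\ll B^{1/2}$. Since $B\ll\|bT\|\,|\det T|_v^{-1}$, only the range $B\ll|\det T|_v^{-2}$ contributes.

This proves the first claim. For unitary $\alpha_v$ the integrand is bounded, so the integral is bounded by a constant times a power of $|\det T|_v^{-1}$. At good primes the implied constants are bounded powers of $v$, and the factor is $1$ when $v\nmid\det T$. The second claim follows.
\end{proof}

\begin{lemma}\label{lem:FJ}
Let $t\in\Q_{>0}$, let $v$ be any place, and let $\Phi\in I_{m+1,v}$. There are finitely many $\Phi_i\in I_{m,v}$ and $\phi_i$ such that
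\[
\cW_{T\oplus t,v}(ug,\Phi)=\sum_i\cW_{T,v}(g,\Phi_i)\,\omega_t(ug)\phi_i(0)
\]
for all $T>0$, $u\in V_m(\Q_v)$ and $g\in G_m(\Q_v)$. For almost all $v$, if $\Phi=\Phi^\circ$ one can take a single term, made of $\Phi^\circ$ and the characteristic function of the standard lattice.
\end{lemma}

\begin{proof}
Let $v$ be finite. Define a smooth function on $J_m(\Q_v)$ by the degree one Jacquet integral
\[
\beta(\gamma)=\int_{\Q_v}\Phi\bigl(\iota(1,\ww)\,\mathbf y(0,z)\,\gamma\bigr)\psi_v(-tz)\,dz.
\]
The element $\iota(1,\ww)$ commutes with $G_m$, and it conjugates $\mathbf y(y,0)$ into a unipotent element of $M_{m+1}$. Therefore
\[
\beta(\mathbf y(y,z)\nn(b)\mm(a)\gamma)=\psi_v(tz)\,\xi_{m+1,v}(\det a)|\det a|_K^{(m+1)/2}\beta(\gamma).
\]
We have $\xi_{m+1,v}=\xi_{m,v}\mu_v$. By induction in stages, the smooth functions with this transformation law form the representation $I_{m,v}\otimes\omega_t$. This means that $\beta(ug)=\sum_i\Phi_i(g)\,\omega_t(ug)\phi_i(0)$ for some $\Phi_i$ and $\phi_i$.

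In the range of absolute convergence, the Jacquet integral of $\Phi$ of index $T\oplus t$ at $\gamma$ is
\[
\int_{\Her_m(\Q_v)}\int_{K_v^m}\beta\bigl(\ww\nn(b)\mathbf y(y,0)\gamma\bigr)\,\psi_v(-\tr Tb)\,dy\,db.
\]
By Fourier inversion, $\int\omega_t(\ww\nn(b)\mathbf y(y,0))\phi(0)\,dy=c_v\phi(0)$, with $c_v\neq0$ independent of $b$ and $\phi$. This gives the identity, once the normalising constants, which do not depend on $T$, are absorbed into the $\Phi_i$. It extends to all unramified twists by Lemma \ref{lem:growth}. For almost all $v$ and spherical $\Phi$, the function $\beta$ is $J_m(\Z_v)$-invariant, and so it is a multiple of the stated tensor. Taking $T=1_m$ shows that the normalised multiple is $1$.

Now let $v=\infty$. For $\Phi=j^{l_{m+1}}$, the identity follows directly from \eqref{eq:Winf}, with a multiple of $j^{l_m}$ and the Gaussian. The complexified Lie algebra of $J_m$, together with $\mathfrak k\oplus\mathfrak p^-$, spans $\mathfrak g_{m+1}$. So $j^{l_{m+1}}$ generates $I_{m+1,\infty}$ under the former, and the general case follows by differentiation.
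\end{proof}

\begin{lemma}\label{lem:rank}
With the notation of Section \ref{sec:count}, let $\lambda\in\Lambda$ have non-zero augmentation. Then $\lambda\Z_p[\cK/\cU_r]$ has rank $\gg_\lambda p^{2r}$ for large $r$.
\end{lemma}

\begin{proof}
Let $1+X$, $1+Y$, $1+Z$ be the elements $\left(\begin{smallmatrix}1&0\\p&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}1+p&0\\0&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}1&p\\0&1\end{smallmatrix}\right)$ of $\cK$. Every element of $\Lambda$ is uniquely a series $\sum c_{ijl}X^iY^jZ^l$. We define its valuation to be $\val=\min(2\,\mathrm{ord}_pc_{ijl}+i+j+l)$. By \cite[Theorem 4.5]{ST}, applied with radius $p^{-1/2}$, this valuation is additive on products and its graded ring is commutative.

Say that $x\in\Lambda$ has {\em gain} $\gamma$ if $\val(xy-yx)\geq\val x+\val y+\gamma$ for all $y\in\Lambda$. Every element has gain $1$, and a product of elements of gain $\gamma$ has gain $\gamma$. The identity
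\[
x^py-yx^p=\sum_{i=1}^p\binom pi(\mathrm{ad}\,x)^i(y)\,x^{p-i}
\]
shows that raising to the $p$-th power increases the gain by at least one. So all monomials in $X^{p^a}$ and $Y^{p^a}$ have gain $a+1$.

The module $M=\Lambda/\Lambda Z=\Z_p[[\cK/\mathcal N]]$ has topological basis $X^iY^j$, and it inherits $\val$. Filter $M/pM$ by the lowest total degree in $X$ and $Y$. The graded module is $\mathbf F_p[X,Y]$, on which $X$ and $Y$ act by multiplication. By hypothesis $\lambda M\neq0$, so there is a largest $b$ with $\lambda M\subset p^bM$. Replacing $\lambda$ by $\lambda g$ with $g\in\cK$ does not change the rank in question. We may thus assume that $\lambda\cdot1=p^by$ with $y\notin pM$. Let $y_0$ be the leading form of $y$ modulo $p$, and let $e$ be its degree.

Put $q=p^{2b+e}$. For $x=X^{qi}Y^{qj}$, consider
\[
m_{ij}=p^{-b}\lambda x\cdot1=xy+p^{-b}(\lambda x-x\lambda)\cdot1\in M.
\]
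Since $x$ has gain $2b+e+1$, the last term has valuation at least $q(i+j)+e+1$. So the leading form of $m_{ij}$ modulo $p$ is $X^{qi}Y^{qj}y_0$, and these forms are linearly independent.

The normal subgroup $\cK_r$ consists of $p^r$-th powers, and $g^{p^r}-1\equiv(g-1)^{p^r}\pmod p$. Hence the kernel of $M/pM\to\mathbf F_p[\cK/\cU_r]$ lies in degree at least $p^r$. The elements $m_{ij}$ with $q(i+j)+e<p^r$ therefore remain linearly independent in $\mathbf F_p[\cK/\cU_r]$, and so also in $\lambda\Q_p[\cK/\cU_r]$. There are $\gg p^{2r}/q^2$ of them.
\end{proof}

\begin{thebibliography}{AGIKMS}

\bibitem[Ato]{Ato} H. Atobe, \emph{A theory of Miyawaki liftings: the Hilbert--Siegel case}, Math. Ann. 376 (2020).

\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.

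\bibitem[AK]{AK} H. Atobe, H. Kojima, \emph{On the Miyawaki lifts of hermitian modular forms}, J. Number Theory 185 (2018).

\bibitem[BLM]{BLM} V. Blomer, X. Li, S. D. Miller, \emph{A spectral reciprocity formula and non-vanishing for $L$-functions on $\GL(4)\times\GL(2)$}, J. Number Theory 205 (2019).

\bibitem[BS]{BS} S. B\"ocherer, C.-G. Schmidt, \emph{$p$-adic measures attached to Siegel modular forms}, Ann. Inst. Fourier 50 (2000).

\bibitem[BLX]{BLX} P. Boisseau, W. Lu, H. Xue, \emph{The global Gan--Gross--Prasad conjecture for Fourier--Jacobi periods on unitary groups}, I--III. Theorem 1.1 is stated in Part I, arXiv:2404.07342, and proved in Part III.

\bibitem[CE]{CE} F. Calegari, M. Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. 170 (2009).

\bibitem[CdVP]{CdVP} D. Casazza, C. de Vera-Piquero, \emph{On $p$-adic $L$-functions for $\GL(2)\times\GL(3)$ via pullbacks of Saito--Kurokawa lifts}, arXiv preprint (2022).

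\bibitem[Duk]{Duk} W. Duke, \emph{The critical order of vanishing of automorphic $L$-functions with large level}, Invent. Math. 119 (1995).

\bibitem[GPSR]{GPSR} S. Gelbart, I. Piatetski-Shapiro, S. Rallis, \emph{Explicit constructions of automorphic $L$-functions}, Lecture Notes in Math. 1254 (1987).

\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[Har]{Har} M. Harris, \emph{$p$-adic representations arising from descent on abelian varieties}, Compositio Math. 39 (1979); correction, ibid. 121 (2000).

\bibitem[Ike06]{Ike06} T. Ikeda, \emph{Pullback of the lifting of elliptic cusp forms and Miyawaki's conjecture}, Duke Math. J. 131 (2006).

\bibitem[Ike08]{Ike08} T. Ikeda, \emph{On the lifting of Hermitian modular forms}, Compos. Math. 144 (2008).

\bibitem[IY]{IY} T. Ikeda, S. Yamana, \emph{On the lifting of Hilbert cusp forms to Hilbert--Siegel cusp forms}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

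\bibitem[IS]{IS} H. Iwaniec, P. Sarnak, \emph{The non-vanishing of central values of automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math. 120 (2000).

\bibitem[JS76]{JS76} H. Jacquet, J. Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. 38 (1976).

\bibitem[JS81]{JS81} H. Jacquet, J. Shalika, \emph{On Euler products and the classification of automorphic representations}, I and II, Amer. J. Math. 103 (1981).

\bibitem[Jan]{Jan} F. Januszewski, \emph{Non-abelian $p$-adic Rankin--Selberg $L$-functions and non-vanishing of central $L$-values}, arXiv:1708.02616.

\bibitem[Kar]{Kar} M. Karel, \emph{Functional equations of Whittaker functions on $p$-adic groups}, Amer. J. Math. 101 (1979).

\bibitem[KV]{KV} M. Kashiwara, M. Vergne, \emph{On the Segal--Shale--Weil representations and harmonic polynomials}, Invent. Math. 44 (1978).

\bibitem[Kha]{Kha} R. Khan, \emph{Simultaneous non-vanishing of $\GL(3)\times\GL(2)$ and $\GL(2)$ $L$-functions}, Math. Proc. Cambridge Philos. Soc. 152 (2012).

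\bibitem[KM]{KM} E. Kowalski, P. Michel, \emph{The analytic rank of $J_0(q)$ and zeros of automorphic $L$-functions}, Duke Math. J. 100 (1999).

\bibitem[KMV]{KMV} E. Kowalski, P. Michel, J. VanderKam, \emph{Rankin--Selberg $L$-functions in the level aspect}, Duke Math. J. 114 (2002).

\bibitem[Laz]{Laz} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).

\bibitem[Li92]{JSLi} J.-S. Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. 428 (1992).

\bibitem[Li09]{XLi} X. Li, \emph{The central value of the Rankin--Selberg $L$-functions}, Geom. Funct. Anal. 18 (2009).

\bibitem[Loe]{Loe} D. Loeffler, \emph{$P$-adic $L$-functions in universal deformation families}, arXiv:2003.13738.

\bibitem[Mar]{Mar} S. Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $\GL_2$}, Ann. of Math. 175 (2012).

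\bibitem[Mok]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem[NT]{NT} J. Newton, J. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms}, Publ. Math. IH\'ES 134 (2021).

\bibitem[ST]{ST} P. Schneider, J. Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).

\bibitem[Shi82]{Shi82} G. Shimura, \emph{Confluent hypergeometric functions on tube domains}, Math. Ann. 260 (1982).

\bibitem[Shi97]{Shi97} G. Shimura, \emph{Euler products and Eisenstein series}, CBMS Regional Conf. Ser. in Math. 93 (1997).

\bibitem[Shin]{Shin} S. W. Shin, \emph{Weak transfer from classical groups to general linear groups}, Essent. Number Theory 3 (2024).

\bibitem[Tak]{Tak} N. Takeda, \emph{Even-degree Hermitian Ikeda lifts via Fourier--Jacobi descent}, arXiv:2609.17396.

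\bibitem[Tun]{Tun} J. Tunnell, \emph{On the local Langlands conjecture for $\GL(2)$}, Invent. Math. 46 (1978).

\bibitem[Wal]{Wal} N. Wallach, \emph{Lie algebra cohomology and holomorphic continuation of generalized Jacquet integrals}, Adv. Stud. Pure Math. 14 (1988).

\bibitem[Yam]{Yam} S. Yamana, \emph{On the lifting of Hilbert cusp forms to Hilbert--Hermitian cusp forms}, Trans. Amer. Math. Soc. 373 (2020).

\end{thebibliography}

\end{document}
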